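\documentclass[11pt,conference]{IEEEtran}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,cite}
\theoremstyle{plain}
\newtheorem{theorem}{\textbf{Theorem}}
\newtheorem{lem}{\textbf{Lemma}}
\theoremstyle{definition}
\newtheorem{definition}{\textbf{Definition}}
\newtheorem{example}{\textbf{Example}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}

\begin{document}

\title{One-Bit Quantization Accuracy under\\ General Spectral Supports}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines how accurately a bounded signal can be represented by one bit, or a few bits, per sample when the decoder is a time-invariant linear filter. For signals on $\Z^d$ with spectrum in a set $\Omega$ of small measure, the optimal worst-case error of one-bit quantization is $2^{-\Theta(1/|\Omega|)}$. The constants do not depend on the dimension, on the number of bands, or on their positions. In particular, oversampling by a factor $\lambda$ along each of $d$ axes yields error $2^{-\Theta(\lambda^d)}$. With $b$ bits per sample the exponent is $(b-O(1))/|\Omega|$. For an arbitrary reconstruction filter, the peak error is bounded above and below by reverse water-filling at two rates that differ by a constant. These results rest on a stability theorem: every noise-shaping loop whose feedback filter has a small enough $\ell_2$ norm can be run forever, without overload, by a causal rule.
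\end{abstract}

\section{Introduction}

Sigma-delta modulation represents an oversampled signal by a sequence of signs, from which a filter recovers the signal. Its approximation theory began with Daubechies and DeVore \cite{DD03}. For a low-pass signal of one variable, oversampled by a factor $\lambda$, G\"unt\"urk \cite{Gun03} obtained error $2^{-c\lambda}$, and Deift, G\"unt\"urk and Krahmer \cite{DGK11} raised the constant to $c\approx0.102$ for small amplitudes. Entropy arguments show that no faster order is possible \cite{Gun03,KW12}. For a general spectrum $\Omega$, Landau's theorem \cite{Lan67} identifies $1/|\Omega|$ as the true oversampling factor. The natural question is whether one-bit quantization attains error $2^{-c/|\Omega|}$ for every $\Omega$. To our knowledge this has been open both for multiband signals and for images. For images $|\Omega|=\lambda^{-2}$, while the guarantees we know of come from one-dimensional loops run along lattice directions (see, e.g., \cite{KV23}) and give at best $2^{-c\lambda}$. Near-optimal rates are available in other settings from decoders that are not convolutions \cite{CG16}.

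If the rounding error is modeled as white noise, the answer is positive, by the noise-shaping theorem of Gerzon and Craven \cite{GC89}. This model ignores overload of the quantizer, which can destabilize the loop permanently. The known deterministic guarantee for general feedback filters bounds their $\ell_1$ norm, and we show below that it cannot handle general spectra. Designers instead limit the peak gain \cite{Lee90} or the power gain of the loop, but these rules do not ensure stability \cite{Sch93}. Dithering or randomized rounding controls overload with high probability on a finite block, at the price of an alphabet that grows with the block length \cite{OE19,QuIP}. This does not give a fixed alphabet on an infinite horizon.

The question for general spectra is suggested by the work of Chen, Eldar and Goldsmith \cite{CEG12} on undersampled channels. They showed that a rate constraint acts on the spectrum only through measure: capacity is given by water-filling over the best frequency set of a prescribed size, however that set is arranged. Their converse passes to periodic systems with guard zones, and their optimal sampler uses filters fitted to the set. Similar features appear under a constraint on the alphabet. The extra obstacle is that the fitted filter now sits inside a nonlinear feedback loop.

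In this paper, we remove that obstacle and answer the question affirmatively. We prove that a bound on the $\ell_2$ norm of the feedback filter suffices for stability, provided the quantizer uses a suitable decision rule. The main tool is the 2026 proof of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL26}, in the elementary form due to Karingula and Lovett \cite{KL26}. We observe that their argument tolerates offsets that are revealed one step at a time, which is exactly what feedback produces. The proof is given in full, so nothing below depends on those preprints.

\section{Quantization Accuracy}

\subsection{System Model}

Signals are real sequences $x=(x_n)_{n\in\Z^d}$ with $\|x\|_\infty\le\mu$, where $0<\mu<1$. An \emph{encoder} maps $x$ to a sequence $q$ with entries in the alphabet $\mathcal A$, which consists of $L\ge2$ equally spaced points from $-1$ to $1$. We write
\[
b=\log_2L,\qquad \sigma=\frac1{L-1},\qquad \kappa=(1-\mu)(L-1).
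\]
Thus $2\sigma$ is the spacing of $\mathcal A$, and $\kappa$ is the headroom $1-\mu$ measured in units of $\sigma$. One-bit quantization is the case $L=2$.

The decoder outputs $\varphi*q$, where $\varphi\in\ell_1(\Z^d)$ is real and nonzero. Its frequency response is $\hat\varphi(\xi)=\sum_k\varphi_ke^{-2\pi\mathrm{i}k\cdot\xi}$ on the torus $\T^d$, which has measure one. We order $\Z^d$ lexicographically by $\prec$. An encoder is \emph{causal} if $q_n$ depends only on the samples $x_m$ with $m\preceq n$.

\subsection{Noise Shaping}

A \emph{feedback filter} is a real $h\in\ell_1(\Z^d)$ supported on $\{k\succ0\}$. Let $G$ be the unit impulse plus $h$, so that $\hat G=1+\hat h$. A noise-shaping loop forms
\begin{equation}
u_n=x_n+\sigma(h*w)_n,\qquad w_n=(q_n-u_n)/\sigma,\label{eq:loop}
\end{equation}
where $q_n\in\mathcal A$ is chosen by some decision rule. Then $q-x=\sigma\,G*w$. If $w$ stays bounded, the error is small at the frequencies where $\hat G$ is small.

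The usual rule takes $q_n$ nearest to $u_n$. It keeps $|w_n|\le1$ whenever $\|h\|_1\le\kappa+1$, and this criterion underlies \cite{Gun03,DGK11}. The next example shows that it is too restrictive for multiband signals.

\begin{example}[Power-residue bands]\label{ex:residue}
Let $d=1$ and $s\ge2$, and let $p\equiv1\pmod{2s}$ be prime. Let $J$ be the group of nonzero $s$th powers modulo $p$. Let $\Omega$ be the union of the closed arcs of length $1/p$ centered at $j/p$, $j\in J$. Then $\Omega=-\Omega$ and $|\Omega|<1/s$.

The average of $e^{-2\pi\mathrm{i}k\xi}$ over $\Omega$ vanishes if $k$ is a nonzero multiple of $p$. If $p\nmid k$, its modulus is at most $\sqrt p/|J|$, by the standard bound on Gauss sums. Hence $|\hat G|\le1/2$ on $\Omega$ forces
\[
\|h\|_1\ge\frac{|J|}{2\sqrt p}=\frac{p-1}{2s\sqrt p}.
\]
For fixed $L$ and $s$ and large $p$, no filter that meets the $\ell_1$ criterion even halves the gain throughout $\Omega$.
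\end{example}

\subsection{Accuracy Definition}

We consider two measures of accuracy. The first fixes the filter, as in halftoning, where $\varphi$ models the eye. The second fixes the spectrum of the signal.

\begin{definition}[\bf Optimal Error]
(1) The optimal error through $\varphi$ is
\[
E(\varphi)=\sup_{\|x\|_\infty\le\mu}\ \inf_q\|\varphi*(x-q)\|_\infty .
\]

(2) Let $\Omega=-\Omega\subset\T^d$ be closed, with $0<|\Omega|<1$ and boundary of measure zero. Let $X_\Omega$ be the set of signals with $\|x\|_\infty\le\mu$ whose distributional Fourier transform is supported in $\Omega$. The optimal error on $\Omega$ is
\[
E(\Omega)=\inf_\varphi\ \sup_{x\in X_\Omega}\ \inf_q\|x-\varphi*q\|_\infty .
\]
\end{definition}

\begin{definition}[\bf Reverse Water-filling]
Let $S=|\hat\varphi|^2$ and $[t]^+=\max(t,0)$. For $R>0$, define
\[
D_\varphi(R)=\int_{\T^d}\min\{S(\xi),\nu\}\,\mathrm d\xi,
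\]
where the water level $\nu>0$ satisfies
\begin{equation}
\int_{\T^d}\frac12\Big[\log_2\frac{S(\xi)}{\nu}\Big]^+\mathrm d\xi=R.\label{eq:level}
\end{equation}
\end{definition}

This is the distortion-rate function of a Gaussian process with power spectrum $S$.

\section{Accuracy Analysis}

\subsection{A Lower Bound on the Error}

We begin with limits that hold for every encoder, causal or not.

\begin{theorem}[\bf Converse]\label{thm:converse}
For every $\varphi$ and every $\Omega$,
\begin{align}
E(\varphi)&\ge\frac{\mu}{\sqrt3}\sqrt{D_\varphi(b+1/3)},\label{eq:convphi}\\
E(\Omega)&\ge\mu\,2^{-b/|\Omega|}.\label{eq:convOmega}
\end{align}
\end{theorem}

Bound (\ref{eq:convOmega}) says that $b$ bits per sample must be shared among $|\Omega|$ degrees of freedom per sample. Bound (\ref{eq:convphi}) is its weighted form, in which bits are spent only on frequencies above the water level. Both are entropy bounds of a familiar kind. We reduce them to periodic problems, a step that also appears in \cite{CEG12}.

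\begin{proof}
Let $F=\{0,\dots,N-1\}^d$ and $M=N^d$. Given $\varphi$ and $\tau>0$, choose a guard width $r$ such that $\sum_{\|k\|_\infty>r}|\varphi_k|\le\tau$.

\emph{Proof of (\ref{eq:convphi}).} Let $\eta>E(\varphi)$. Let $x$ be $N$-periodic, with entries on $F$ that are independent and uniform on $[-\mu,\mu]$. Some $q$ satisfies $\|\varphi*(x-q)\|_\infty\le\eta$. Replace $q$ by the periodic extension of its restriction to $F$. On $F$, this changes $\varphi*q$ by at most $2\|\varphi\|_1$ within distance $r$ of the boundary, and by at most $2\tau$ elsewhere.

Let $\Phi$ be cyclic convolution by $\varphi$ on $\R^F$, and now let $q\in\mathcal A^F$ minimize $\|\Phi(x-q)\|_2$, with ties broken in a fixed order. Since $\tau$ is arbitrary,
\begin{equation}
\|\Phi(x-q)\|_2^2\le M(\eta^2+o(1))\label{eq:periodic}
\end{equation}
as $N\to\infty$, uniformly in $x$.

Let $\Sigma$ be the covariance of $x-\mathbb E[x\mid q]$. It is at most $(\mu^2/3)I$ in the semidefinite order, and $\operatorname{tr}(\Phi^*\Phi\Sigma)\le\mathbb E\|\Phi(x-q)\|_2^2$. The conditional differential entropy of $x$ given $q$ is at least $M\log_2(2\mu)-Mb$ and at most $\frac12\log_2\det(2\pi e\Sigma)$. Let $a_j\in(0,1]$ be the diagonal entries of $3\Sigma/\mu^2$ in the Fourier basis. Hadamard's inequality gives
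\begin{equation}
\frac1{2M}\sum_{j\in F}\log_2\frac1{a_j}\le b+\frac12\log_2\frac{\pi e}6\le b+\frac13.\label{eq:hadamard}
\end{equation}

Let $\nu$ be the water level for $R=b+1/3$. For $t\ge0$ and $0<a\le1$, minimizing over $a$ shows that
\[
ta+\nu\ln(1/a)\ge\min\{t,\nu\}+\nu[\ln(t/\nu)]^+ .
\]
Apply this with $t=S(j/N)$ and $a=a_j$, and average over $j$. Since $S$ is continuous, (\ref{eq:level}) and (\ref{eq:hadamard}) yield
\[
\frac1M\sum_{j\in F}S(j/N)\,a_j\ge D_\varphi(b+1/3)-o(1).
\]
The left side equals $3\operatorname{tr}(\Phi^*\Phi\Sigma)/(\mu^2M)$. Comparison with (\ref{eq:periodic}) proves (\ref{eq:convphi}).

\emph{Proof of (\ref{eq:convOmega}).} Suppose that $\varphi$ achieves error at most $\eta$ on $X_\Omega$. The real $N$-periodic sequences with frequencies in $\Omega$ form a space of dimension $k=(|\Omega|+o(1))M$, which we equip with the supremum norm. Its ball of radius $\mu$ lies in $X_\Omega$.

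If the codes of two signals in this ball agree on $F$ and on a surrounding zone of width $r$, then the signals differ by at most $2(\eta+\tau)$. The ball is therefore covered by $L^{(N+2r)^d}$ closed sets of diameter at most $2(\eta+\tau)$. By the Brunn--Minkowski inequality, each such set $Y$ has $\operatorname{vol}Y\le2^{-k}\operatorname{vol}(Y-Y)$, which is at most the volume of a ball of radius $\eta+\tau$. Hence
\[
L^{(N+2r)^d}\ge\big(\mu/(\eta+\tau)\big)^k .
\]
Let $N\to\infty$ and then $\tau\to0$.
\end{proof}

\subsection{Achievability}

Both bounds are attained after a constant loss in rate. Define
\begin{equation}
\gamma=\frac{\kappa\min\{\kappa,2\}}{160},\qquad\rho=\frac12\log_2(1+\gamma^2).\label{eq:rho}
\end{equation}

\begin{theorem}[\bf Achievability]\label{thm:achieve}
For every $\varphi$ and every $\Omega$,
\begin{align}
E(\varphi)&\le\frac{82}{1-\mu}\sqrt{D_\varphi(\rho)},\label{eq:achphi}\\
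E(\Omega)&\le\frac{82}{1-\mu}\,2^{-\rho/|\Omega|}.\label{eq:achOmega}
\end{align}
Causal encoders suffice. The rate $\rho$ depends only on $L$ and $\mu$, is positive for all $L\ge2$, and satisfies
\begin{equation}
\rho\ge b-8-\log_2\frac1{1-\mu}.\label{eq:gap}
\end{equation}
\end{theorem}

For fixed $\mu$ and $L=2$, Theorems \ref{thm:converse} and \ref{thm:achieve} give $\log_2(1/E(\Omega))=\Theta(1/|\Omega|)$ as $|\Omega|\to0$, uniformly over all dimensions and all shapes of $\Omega$.

We will fit $|\hat G|$ to the water-filling solution. This controls the $\ell_2$ norm of $h$ but not its $\ell_1$ norm, so we need a new stability criterion.

\begin{theorem}[\bf Stability]\label{thm:stable}
Let $h$ be a feedback filter with $\|h\|_2\le\gamma$, and let $\varphi\in\ell_1(\Z^d)$. There is a causal encoder such that, for every $x$ with $\|x\|_\infty\le\mu$, the loop equations (\ref{eq:loop}) hold with $\|u\|_\infty\le1$ and $\|w\|_\infty\le3$, and
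\begin{equation}
\|\varphi*(x-q)\|_\infty\le\frac{80}{\kappa}\,\|\varphi*G\|_2.\label{eq:stable}
\end{equation}
\end{theorem}

Each rounding error adds a shifted multiple of $h$ to the future quantizer inputs, so stability is a vector balancing problem. It differs from the usual one because the admissible multipliers $(\mathcal A-u_n)/\sigma$ depend on the input and on earlier decisions. The following lemma offers a whole interval of safe multipliers at every step. The backward construction of convex sets goes back to Banaszczyk \cite{Ban98}. The use of translation distances and the splitting operation are taken from \cite{GFL26,KL26}.

\begin{lem}\label{lem:balance}
Let $0<\delta\le1$, and let $v_1,\dots,v_T\in\R^m$ satisfy $\|v_s\|_2\le\delta/(9\pi)$. There are sets $K_0,\dots,K_T\subset\R^m$, with $0\in K_0$ and $K_T\subset[-1,1]^m$, that have the following property. For every $s\ge1$ and $y\in K_{s-1}$, there is a closed interval $I$ of length $2$ that meets $[-\delta,\delta]$ and satisfies $y+tv_s\in K_s$ for all $t\in I$.
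\end{lem}

\begin{proof}
Let $f(y)=\prod_i\cos(\pi y_i/2)$ on $[-1,1]^m$, and $f=0$ elsewhere. Then $p_T=f^2$ is a probability density with mean zero. For $s=T,\dots,1$, we define a density $p_{s-1}$ on $\R^m\times\{0,1\}^{T-s+1}$ by adding one binary coordinate:
\begin{align*}
p_{s-1}(y,0,z)&=\tfrac12\max_\pm\,p_s(y\pm3v_s,z),\\
p_{s-1}(y,1,z)&=\tfrac12\min_\pm\,p_s(y\pm3v_s,z).
\end{align*}
The maximum and minimum of two numbers add up to their sum. So this step preserves the total mass, the mean of $y$, and the distribution of the old binary coordinates $z$.

\emph{Translation distances.} For $v\in\R^m$, let
\[
\Delta_s(v)=\tfrac12\sum_z\int|p_s(y+v,z)-p_s(y,z)|\,\mathrm dy .
\]
Sorting two pairs of real numbers does not increase the $\ell_1$ distance between them. Hence $\Delta_{s-1}(v)\le\Delta_s(v)$. Also $\|f\|_{L_2}=1$, and the partial derivatives of $f$ are orthogonal in $L_2$, each with norm $\pi/2$. The Cauchy--Schwarz inequality gives
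\[
\Delta_T(v)\le\|f(\cdot+v)-f\|_{L_2}\le\|v\cdot\nabla f\|_{L_2}=\frac\pi2\|v\|_2 .
\]
Let $\theta_s$ be the probability under $p_{s-1}$ that the new coordinate equals $1$. Then
\begin{equation}
1-2\theta_s=\Delta_s(6v_s)\le3\pi\|v_s\|_2\le\delta/3,\label{eq:theta}
\end{equation}
and in particular $\theta_s\ge1/3$.

\emph{The sets.} Let $C_s$ be the convex hull of $\{p_s>0\}$, and put
\[
K_s=\{y:(y,\theta_{s+1},\dots,\theta_T)\in C_s\}.
\]
Then $K_T=(-1,1)^m$. The mean of $p_0$ is $(0,\theta_1,\dots,\theta_T)$. In finite dimensions the mean of a distribution lies in every convex set that carries it, so $0\in K_0$.

\emph{The interval.} Let $y\in K_{s-1}$. Write $(y,\theta_s,\dots,\theta_T)$ as a convex combination, with weights $\alpha_j$, of points $(y_j,e_j,z_j)$ at which $p_{s-1}>0$. The points with $e_j=1$ have total weight $\theta_s$. For each of them, both points $(y_j\pm3v_s,z_j)$ lie in $C_s$, and so does the segment between them. For each point with $e_j=0$, some sign $\epsilon_j$ has $(y_j+3\epsilon_jv_s,z_j)\in C_s$. Averaging with the weights $\alpha_j$ shows that $y+tv_s\in K_s$ whenever
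\[
|t-c|\le3\theta_s,\qquad c=3\sum_{j:\,e_j=0}\alpha_j\epsilon_j .
\]
This interval has length $6\theta_s\ge2$. Since $|c|\le3(1-\theta_s)$, its distance from the origin is at most $3(1-2\theta_s)\le\delta$, by (\ref{eq:theta}). Take a closed subinterval of length $2$ that contains its point nearest to the origin.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Put $\delta=\min\{1,\kappa/2\}$, so that $\gamma=\kappa\delta/80$. Put $g=\varphi*G\in\ell_1$. We first work on the box $F=\{-N,\dots,N\}^d$, listed in lexicographic order. To each $s\in F$ we assign the vector
\[
v_s=\Big(\frac2\kappa\,h_{n-s}\Big)_{n\in F}\oplus\Big(\frac{\delta\,g_{n-s}}{40\|g\|_2}\Big)_{n\in F},
\]
omitting the second block if $g=0$. Each block has norm at most $\delta/40$. Since $\sqrt2/40<1/(9\pi)$, Lemma \ref{lem:balance} applies. Fix its sets, together with one interval for each step and each point. None of these depends on $x$.

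\emph{The decision rule.} Start from $y=0$, and set $w=0$ outside $F$. At site $s$, compute $u_s=x_s+\sigma(h*w)_s$, which involves only earlier values of $w$. Let $\tilde u_s$ be $u_s$ clipped to $[-1+\sigma\delta,\,1-\sigma\delta]$, and let $I$ be the interval supplied for the current $y$. The closed interval $\tilde u_s+\sigma I$ has length $2\sigma$ and meets $[-1,1]$, so it contains a point of $\mathcal A$. Let $q_s$ be the smallest such point. Set $w_s=(q_s-\tilde u_s)/\sigma$, and replace $y$ by $y+w_sv_s$. Since $w_s\in I$, we have $|w_s|\le3$, and $y$ lies in the next set of the lemma.

\emph{Clipping never occurs.} After the last site, $y=\sum_sw_sv_s$ has all coordinates in $[-1,1]$. The two blocks give, for every $n\in F$,
\begin{equation}
|(h*w)_n|\le\kappa/2,\qquad|(g*w)_n|\le40\|g\|_2/\delta.\label{eq:blocks}
\end{equation}
Because $h$ is supported on $\{k\succ0\}$, the value $(h*w)_n$ in (\ref{eq:blocks}) is the one that was used at site $n$. Therefore
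\[
|u_n|\le\mu+\sigma\kappa/2=1-\sigma\kappa/2\le1-\sigma\delta .
\]
Thus $\tilde u_n=u_n$, and (\ref{eq:loop}) holds on $F$.

\emph{Infinite horizon.} Let $q^N,w^N$ be the sequences just constructed. Fix one free ultrafilter on the positive integers, and let $q_n,w_n$ be the limits of $q_n^N,w_n^N$ along it. Then $q_n\in\mathcal A$, and $q_n$ depends only on the samples $x_m$ with $m\preceq n$. Since $h,g\in\ell_1$ and $|w_n^N|\le3$, the convolutions converge as well. Hence (\ref{eq:loop}) and (\ref{eq:blocks}) hold on all of $\Z^d$. Finally, $\varphi*(q-x)=\sigma\,g*w$ and $\sigma/\delta\le2/\kappa$, which gives (\ref{eq:stable}).
\end{proof}

It remains to design the filter. We use spectral factorization with respect to a half-space of $\Z^d$, as in Helson and Lowdenslager \cite{HL58}.

\begin{proof}[Proof of Theorem \ref{thm:achieve}]
Let $\nu$ be the water level for $R=\rho$, and set
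\[
\psi_0=\rho\ln2-\tfrac12[\ln(S/\nu)]^+ .
\]
This function is continuous and even, has mean zero by (\ref{eq:level}), and is at most $\rho\ln2$. Moreover,
\[
Se^{2\psi_0}=2^{2\rho}\min\{S,\nu\}.
\]
The Fej\'er means of $\psi_0$ are even, have mean zero, obey the same upper bound, and converge uniformly to $\psi_0$. Choose one of them, $\psi=\sum_kc_ke^{-2\pi\mathrm{i}k\cdot\xi}$, with
\begin{equation}
\int Se^{2\psi}\le(82/81)^2\,2^{2\rho}D_\varphi(\rho).\label{eq:fejer}
\end{equation}
Here $c_0=0$, and $c_k=c_{-k}$ is real. Define
\[
\hat G(\xi)=\exp\Big(2\sum_{k\succ0}c_ke^{-2\pi\mathrm{i}k\cdot\xi}\Big).
\]
The exponential series converges in $\ell_1$, and $\{k\succ0\}$ is closed under addition. So $\hat G=1+\hat h$ for a feedback filter $h$. Since $|\hat G|=e^\psi\le2^\rho$, Parseval's identity gives
\[
\|h\|_2^2=\int|\hat G|^2-1\le2^{2\rho}-1=\gamma^2 .
\]
Theorem \ref{thm:stable} therefore applies, and $\|\varphi*G\|_2^2$ is the left side of (\ref{eq:fejer}). Since $2^\rho\le1+\gamma\le1+\kappa/80$ and $\kappa\ge1-\mu$, we have $80\cdot2^\rho/\kappa\le81/(1-\mu)$. This proves (\ref{eq:achphi}).

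For (\ref{eq:achOmega}), take $\hat\varphi$ smooth and even, with $0\le\hat\varphi\le1$ and $\hat\varphi=1$ on a neighborhood of $\Omega$. Then $\varphi*x=x$ for all $x\in X_\Omega$. Let $\beta$ be the measure of the support of $\hat\varphi$. By (\ref{eq:level}), $\rho\le(\beta/2)\log_2(1/\nu)$, and hence
\[
D_\varphi(\rho)\le\nu\le2^{-2\rho/\beta}.
\]
Since $\Omega$ is closed, $\beta$ can be taken arbitrarily close to $|\Omega|$. Now (\ref{eq:achOmega}) follows from (\ref{eq:achphi}).

To check (\ref{eq:gap}), note that $\kappa\ge(1-\mu)L/2$. If $\kappa\ge2$, then $\rho\ge\log_2(\kappa/80)$, which is enough. If $\kappa<2$, the right side of (\ref{eq:gap}) is negative.
\end{proof}

\section{Discussion}

We close with several consequences of these bounds and with their limitations.

\textbf{Geometry of the spectrum}. Splitting a band into many pieces, or moving the pieces, does not change the order of the optimal exponent. The sets of Example \ref{ex:residue} admit one-bit error $O(2^{-\rho s})$, uniformly in $p$, although the $\ell_1$ criterion gives no useful attenuation on them.

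\textbf{Images}. For $\Omega=[-\frac1{2\lambda},\frac1{2\lambda}]^d$, the optimal one-bit error is $2^{-\Theta(\lambda^d)}$, so oversampling along every axis contributes to the exponent. Smooth filters are covered too. Take the Gaussian blur $\hat\varphi(\xi)=e^{-\lambda^2\|\xi\|_2^2}$ on $[-\frac12,\frac12]^d$. For $t\le\lambda^2/2$, the water level $e^{-t}$ corresponds to a rate proportional to $t^{1+d/2}\lambda^{-d}$. For fixed $d$, $L$ and $\mu$, it follows that
\[
\log(1/E(\varphi))=\Theta\big(\lambda^{2d/(d+2)}\big).
\]

\textbf{Larger alphabets}. By (\ref{eq:gap}), a causal encoder with a convolutional decoder comes within $8+\log_2\frac1{1-\mu}$ bits per sample of the entropy exponent in (\ref{eq:convOmega}). The leading constant is therefore sharp as $b\to\infty$, for every spectrum.

\textbf{Analog error}. Suppose that $\hat\varphi$ is smooth and supported in $[-\frac14,\frac14]^d$, and that the decoder uses the corresponding bandlimited kernel on $\R^d$. Interpolation with a Schwartz function bounds the supremum of the error on $\R^d$ by $C_d$ times its supremum on $\Z^d$. The low-pass result thus holds between the samples as well.

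\textbf{Design rules}. The hypothesis of Theorem \ref{thm:stable} is the power-gain condition $\int|\hat G|^2\le1+\gamma^2$, and it is implied by the peak-gain condition $\sup|\hat G|^2\le1+\gamma^2$. Both empirical rules therefore become theorems, with a conservative constant, once the decision may use the whole state of the loop. We make no such claim for nearest-level rounding.

\textbf{What remains open}. We have determined the order of the one-bit exponent, not its best constant. For $L=2$, (\ref{eq:rho}) gives only $\rho\approx2.8\times10^{-5}(1-\mu)^4$, so on a single interval in one dimension the constant of \cite{DGK11} remains much better. Our decision rule is also an existence result, and we do not know an efficient implementation.

\end{document}
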